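# Bose-Einstein condensation of trapped dipolar hard spheres: the Gross-Pitaevskii limit at finite temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Operator inequalities are used to determine the equilibrium state of $N$ harmonically trapped hard spheres with aligned dipoles. We let $N\to\infty$ at fixed $Na$, $T/T_c$, and relative dipole strength $\varepsilon$, where $a$ is the sphere diameter. We prove that the interaction free energy and the condensate are given by the dipolar Gross-Pitaevskii functional with a dipole-dependent scattering length. This holds for every $\varepsilon$ below the threshold for self-bound clusters and fails above it. The threshold is proved to be positive. With a three-body core of range a sufficiently large fixed multiple of $a$, it exceeds $0.6$. For all $Na$ and all $T<T_c$, the dipoles lower the free energy in a sufficiently elongated cigar-shaped trap and raise it in a sufficiently flat disk-shaped trap.

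## I. INTRODUCTION

Condensates of dilute atomic vapors are usually described by Gross-Pitaevskii (GP) theory [1]. Since the condensation of chromium, experiments have also reached gases with appreciable dipole-dipole forces [2]. These forces are anisotropic, partly attractive, and of long range, so the usual justification of GP theory does not apply to them.

Yi and You [3] proposed the pseudopotential now in general use. Within the resulting mean-field theory, Santos *et al.* [4] showed that the trap shape controls stability, and O'Dell *et al.* [5] solved the Thomas-Fermi limit. Nho and Landau [6] simulated up to 125 dipolar hard spheres at finite temperature. They found a net dipolar attraction in a cigar-shaped trap and a net repulsion in a disk-shaped one. Diffusion Monte Carlo calculations [7] then indicated that GP theory is accurate at $T=0$ if the scattering length is allowed to depend on the dipole moment.

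For repulsive short-range forces, the GP limit is a theorem, due to Lieb, Seiringer, and Yngvason [8] at $T=0$ and to Deuchert, Seiringer, and Yngvason [9] at $T>0$. Energy asymptotics are also known for short-range potentials with a shallow or narrow negative part [10]. For dipoles the closest result is Triay's [11]. It treats ground states for soft potentials $N^{3\beta-1}w(N^\beta x)$, with $\beta<15/43$ in a harmonic trap, or $\beta<2/3$ under an additional stability assumption. In that regime the Born approximation is exact. The GP limit corresponds to $\beta=1$, and Reichmann and Triay [12] list it as open for dipoles.

In this paper we derive that limit for the Hamiltonian of Ref. [6], at zero and positive temperature, throughout the range below the binding threshold. We also bound the threshold and prove the dependence on trap geometry.

Several tools are borrowed. These are Dyson's nearest-neighbor argument and his replacement of a hard core by a soft potential [13], the use of only high momenta in this replacement [14], a decomposition over balls in the spirit of Fefferman and de la Llave [15], and Onsager's inequality [16]. Cutoffs on close triples appear, for example, in Ref. [17]. The form of Theorem 2 follows Ref. [9]. The main new steps are Lemmas 3 and 5.

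Section II defines the model and develops the estimates. Section III contains the theorems and their application to the two trap shapes. Section IV concludes.

## II. DESCRIPTION OF THE SYSTEM AND ANALYTICAL METHOD

In units $\hbar=2m=k_B=1$, the Hamiltonian is
$$
H=\sum_{i=1}^N h_i+W,\qquad W=\mu^2\sum_{i<j}K(x_i-x_j),\qquad K(x)=\frac{1-3\cos^2\theta}{r^3}. \tag{1}
$$
Here $h=-\nabla^2+V$, with $V=\frac14\sum_\nu\omega_\nu^2x_\nu^2$, has levels $e_0<e_1\le\dots$. We put
$$
a=\alpha/N,\qquad \mu^2=6\varepsilon a,
$$
so that $\varepsilon\ge0$ is the parameter $\varepsilon_{dd}$ of Ref. [6].

Fix $b\ge1$. A wave function is *admissible* if it is symmetric, vanishes when some distance $r_{ij}\le a$, and vanishes when some particle has two others within $ba$. For $b=1$ the last condition adds nothing, and the model is that of Ref. [6]. For $b>1$ it adds a three-body core. We take the Friedrichs extension of $H$.

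With $t_i=\min_{j\ne i}r_{ij}$ and $0<\sigma<1$, define
$$
\mathcal T=\sum_i\int|\nabla_i\Psi|^2,\qquad
\mathcal T_\sigma=\sum_i\int(a/t_i)^{1-\sigma}|\nabla_i\Psi|^2\le\mathcal T .
$$
Let $\mathcal T_{\mathcal N}$ be the contribution to $\mathcal T$ from a set $\mathcal N$ of configurations. Many-body inequalities refer to expectation values in admissible $\Psi$. Positive constants $C,c$ never depend on $N$. In Lemmas 2–5 they are also independent of the cutoffs $R,L,\Lambda$.

The binding threshold is
$$
\varepsilon_*(b)=\sup\{\varepsilon:\ \mathcal T+W\ge0\text{ for every particle number}\}.
$$
By scaling it does not depend on $a$. Since $W$ is linear in $\varepsilon$, for $\varepsilon<\varepsilon_*(b)$ and small $\eta>0$ we have
$$
(1-2\eta)\mathcal T+W\ge0. \tag{2}
$$

**Scattering length.** The scattering length $aA(\varepsilon)$ is defined by $A=\inf_fA_f$, where
$$
8\pi aA_f=\int_{r>a}\left[2|\nabla f|^2+\mu^2K(f^2-1)\right]. \tag{3}
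$$
The real function $f\in H^1_{\rm loc}$ vanishes for $r\le a$ and equals 1 outside a bounded set. By density we may take $f$ Lipschitz. We may also take it even and nonnegative, since passing to $\{[f(x)^2+f(-x)^2]/2\}^{1/2}$ does not increase $A_f$.

**Lemma 1.** *$A$ is concave, $A(0)=1$, and $A(\varepsilon)<1$ for $\varepsilon>0$. If $\varepsilon<1$ and $q^2=6\varepsilon^2/[5(1-\varepsilon)]<\pi^2$, then $A\ge q\cot q$. There is $\varepsilon_c\in(0.6,1)$ such that $A>\varepsilon$ for $\varepsilon<\varepsilon_c$ and $A<\varepsilon$ for $\varepsilon>\varepsilon_c$.*

*Proof.* Set $a=1$. As an infimum of affine functions, $A$ is concave. For radial $f$ the dipolar term vanishes, and the infimum 1 is approached at $f=1-1/r$. Adding a small positive radial bump times $P_2(\cos\theta)$ lowers Eq. (3) at first order if $\varepsilon>0$.

For even $f$, let $f_0(r)$ be its angular mean and $y(r)^2$ its angular variance. Only angular momenta $l\ge2$ occur in $f-f_0$, and $K=-2P_2/r^3$. Half the angular mean of the integrand is therefore at least
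$$
f_0'^2+\frac{6y^2}{r^2}-\frac{6\varepsilon}{r^3}\Big(\frac{2|f_0|y}{\sqrt5}+y^2\Big)\ge f_0'^2-\frac{q^2f_0^2}{r^4}.
$$
With $s=1/r$ this gives $A_f\ge\int_0^1[(df_0/ds)^2-q^2f_0^2]\,ds\ge q\cot q$. In particular $A(0.6)>0.61$. Also, some $f$ has $A_f<\varepsilon$ near $\varepsilon=1$. Concavity gives the last claim. ∎

**The GP functional.** For a number $A'$ let
$$
\hat w_{A'}(k)=8\pi\alpha\,[A'+\varepsilon(3\cos^2\theta_k-1)],\qquad
I_{A'}[\rho]=\frac12\int\hat w_{A'}|\hat\rho|^2\frac{d^3k}{(2\pi)^3}.
$$
For $\varepsilon<\varepsilon_c$ we have $\hat w_A>0$, and we define
$$
E(\varepsilon)=\min_{\|\phi\|^2=n_0}\Big\{\langle\phi,(h-e_0)\phi\rangle+I_A[|\phi|^2]\Big\}. \tag{4}
$$
The minimizer exists, is unique up to a phase, and can be taken nonnegative (Ref. [11], Theorem 1 and the discussion after its proof). We call it $\phi$, and write $I=I_A[\phi^2]$ and $u=w_A*\phi^2$.

The Sobolev and Calderón-Zygmund inequalities give $u\phi\in L^2$. The GP equation then gives $\phi\in H^2$, so $\widehat{\phi^2}\in L^1$. Hence $u$ is bounded and vanishes at infinity. For $n_0>0$, $\phi$ is the ground state of $h+u$. Thus
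$$
n_0\,[\inf\operatorname{spec}(h+u)-e_0]=E+I. \tag{5}
$$

**Close pairs.** The hard core allows the kinetic energy to control a sum over all pairs.

**Lemma 2.** $\displaystyle a^{1+\sigma}\sum_{i\ne j}r_{ij}^{-3-\sigma}\le24\cdot2^\sigma\sigma^{-3}\,\mathcal T_\sigma .$

*Proof.* Fix all coordinates but $x_i$, and divide space into the Voronoi cells of the other particles. Along a ray from the center of a cell, $\Psi$ vanishes at $r=a$. The Schwarz inequality gives $|\Psi|^2\le a^{-\sigma}\sigma^{-1}\int r^{1+\sigma}|\partial_r\Psi|^2dr$, with the integral restricted to the cell. Integrating against $r^{-1-\sigma}dr$, then over rays and cells, yields
$$
a^{1+\sigma}\sum_it_i^{-3-\sigma}\le\sigma^{-2}\mathcal T_\sigma .
$$
The balls of radii $t_j/2$ about the points $x_j$ are disjoint, and $|x-x_i|^{-3-\sigma}$ is subharmonic away from $x_i$. Hence
$$
\frac\pi6\sum_{j\ne i}t_j^3r_{ij}^{-3-\sigma}\le\int_{|x|>t_i/2}|x|^{-3-\sigma}dx=\frac{4\pi2^\sigma}{\sigma t_i^\sigma}.
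$$
Divide by $t_i^3$, sum over $i$, and use $(t_j/t_i)^3+(t_i/t_j)^3\ge2$. ∎

**Decomposition over scales.** For a ball $B$ of diameter $D$ and center $y$, put $\xi(x)=2(x-y)/D$ in $B$ and $\xi=0$ elsewhere. Consider the matrix
$$
G_D(x-x')=|B|^{-1}\int\xi(x)\otimes\xi(x')\,dy .
$$
It vanishes for $t=|x-x'|/D\ge1$. For $t<1$, integration over the lens of possible centers gives its eigenvalues along and across $x-x'$:
$$
G_\parallel=\tfrac32\int_t^1(1-s^2)(s^2-2st)\,ds=\tfrac15-\tfrac34t+t^3-\tfrac9{20}t^5,
$$
$$
G_\perp=\tfrac38\int_t^1(1-s^2)^2ds=\tfrac15-\tfrac38t+\tfrac14t^3-\tfrac3{40}t^5 .
$$
They satisfy
$$
\int_0^1t^2G_\parallel\,dt=-\frac1{96},\quad\int_0^1t^2G_\perp\,dt=\frac1{192},\quad\int_0^ts^2(G_\parallel+2G_\perp)\,ds=t^3G_\perp(t). \tag{6}
$$
For $A'\ge\varepsilon$ define
$$
U_R=192\int_R^\infty\operatorname{tr}(MG_D)\frac{dD}{D^4},\qquad M=\mu^2\,\hat z\otimes\hat z+2a(A'-\varepsilon)\mathbb 1\ge0 . \tag{7}
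$$
This potential has three properties.

1. $U_R=\mu^2K$ for $r\ge R$.
2. $U_R(x)=aR^{-3}U(x/R)$, where $U$ is bounded and continuous and $\int_{r<1}U=8\pi A'$.
3. $N\hat U_R(k)=\hat w_{A'}(k)\,z(R|k|)$, where $0\le z\le1$ and $z(0+)=1$.

The first follows from Eq. (6). If $M$ is replaced by $\mathbb 1$, Eq. (6) gives $U_R=192R^{-3}G_\perp(r/R)$, whose integral is $4\pi$. The second property follows by angular averaging. Finally, $\xi$ is the gradient of a radial function, so $\hat G_D$ equals $D^3k\otimes k/k^2$ times a nonnegative function of $D|k|$. This gives the third, with the normalization fixed by the case $M=\mathbb 1$.

The next lemma bounds the cost of discarding the scales between $R$ and $L$, uniformly in the density.

**Lemma 3.** *For $a\le R<L\le\infty$,*
$$
\sum_{i<j}(U_R-U_L)(x_i-x_j)\ge-C(a/R)^{\sigma/4}\,\mathcal T_\sigma . \tag{8}
$$
*Moreover, $W\ge-692\,\varepsilon\,\mathcal T$.*

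*Proof.* It suffices to treat $M=m\,e\otimes e$, with $e$ a unit vector and $0\le m\le Ca$. For a ball $B$, let $n$ be the number of particles in it. Put $z_i=e\cdot\xi(x_i)$ and $S=\sum_{i\ne j}z_iz_j$. The left side of Eq. (8) equals
$$
\int_R^LdD\int\frac{dy}{|B|}\,\gamma S,\qquad\gamma=96\,mD^{-4}.
$$
For a constant vector $v$, the field
$$
Z=\frac D{20}\big[(|\xi|^2-3)v+2(\xi\cdot v)\xi\big]
$$
is tangent to $\partial B$, has divergence $\xi\cdot v$, and obeys $|Z|\le d|v|$ with $d=3D/20$. Expanding $\int_B|\kappa\nabla\psi-Z\psi|^2\ge0$, with $\kappa>0$, gives
$$
\int_B\Big[\kappa|\nabla\psi|^2+\big(\xi\cdot v+d^2|v|^2/\kappa\big)|\psi|^2\Big]\ge0 .
$$
Apply this in the variable $x_i\in B$ whenever another particle lies in $B$, with $v=p_n\,e\sum_{j\ne i}z_j$. This vector does not depend on $x_i\in B$. Now sum over $i$, using
$$
\sum_{i:\,x_i\in B}\Big(\sum_{j\ne i}z_j\Big)^2=(n-2)S+(n-1)\sum_jz_j^2 .
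$$
For $n\ge2$ choose $p_n\in[0,\gamma]$ so that $p_n+d^2p_n^2(n-2)/\kappa=\gamma$. The result is
$$
\kappa\mathcal T_B+\gamma S\ge-d^2\gamma^2\kappa^{-1}n(n-1),
$$
where $\mathcal T_B$ is the kinetic energy of the particles in $B$ on the event $n\ge2$.

Take $\kappa=s(1-\sigma)a^{1-\sigma}D^{\sigma-2}$ with $s>0$, and integrate over $y$ and $D$. Particle $i$ contributes to $\mathcal T_B$ only if $D\ge t_i$. The left side of Eq. (8) is therefore at least
$$
-s\mathcal T_\sigma-\frac{(14.4\,m)^2}{s(1-\sigma)a^{1-\sigma}}\sum_{i\ne j}\int_R^\infty\Omega(r_{ij}/D)\frac{dD}{D^{4+\sigma}}, \tag{9}
$$
where $\Omega(t)=(1-t)_+^2(1+t/2)$ is the relative overlap of two balls.

The integral is at most $\max(r_{ij},R)^{-3-\sigma}\le R^{-\sigma/2}r_{ij}^{-3-\sigma/2}$. Use Lemma 2 with exponent $\sigma/2$, note that $\mathcal T_{\sigma/2}\le\mathcal T_\sigma$, and take $s=(a/R)^{\sigma/4}$. This proves Eq. (8).

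For the bound on $W$ take $m=6\varepsilon a$, $e=\hat z$, $R=a$, $L=\infty$, and $\sigma=1/2$. The integral in Eq. (9) is then $\frac8{273}r_{ij}^{-7/2}$. Since $2\cdot\frac8{273}\cdot192\sqrt2<16$, Lemma 2 gives
$$
W\ge-\big[s+16(86.4\,\varepsilon)^2/s\big]\mathcal T .
$$
The minimum of the bracket is $691.2\,\varepsilon$. ∎

**Isolated pairs.** In the absence of close triples, the two-body problem produces the potential $U_R$.

**Lemma 4.** *Let $\varepsilon<\varepsilon_c$ and $\varepsilon<A'<A$. Take $\eta>0$ small enough and then $R/a$ large enough. Suppose that $\Psi$ vanishes whenever a particle has two others within $R$, and that $\mathcal N$ contains all configurations with a pair within $R$. Then*
$$
(1-2\eta)\mathcal T_{\mathcal N}+W\ge\sum_{i<j}U_R(x_i-x_j).
$$

*Proof.* Each particle belongs to at most one pair with $r_{ij}<R$. Also $|\nabla_i\Psi|^2+|\nabla_j\Psi|^2\ge2|\nabla_x\Psi|^2$, where $x=x_i-x_j$. Set $a=1$. By property 1, it suffices to show that
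$$
\int_{r<R}\Big[2(1-2\eta)|\nabla\psi|^2+(\mu^2K-U_R)\psi^2\Big]\ge0 \tag{10}
$$
for real $\psi$ vanishing on $r\le1$.

Let $m$ be the mean of $\psi$ on the ball. By continuity we may assume $m\neq0$. Put $\zeta=\psi-m$ and $G=\int|\nabla\psi|^2$. The Hardy and Poincaré inequalities give $\int\zeta^2/r^2\le CG$.

Let $\chi=\min\{1,2\ln(R/r)/\ln R\}$, and set $f=m+\chi\zeta$ in the ball and $f=m$ outside. Then $\int|\nabla f|^2\le(1+C/\ln R)G$. Since $K$ has zero angular mean and $f=\psi$ for $r<\sqrt R$, the Schwarz inequality gives
$$
\Big|\int_{r<R}K\psi^2-\int_{r>1}K(f^2-m^2)\Big|+\Big|\int_{r<R}U_R\psi^2-8\pi A'm^2\Big|\le CR^{-1/4}(G+m^2).
$$
Apply Eq. (3) to $f/m$ with $\varepsilon'=\varepsilon/(1-3\eta)$. The left side of Eq. (10) is then at least
$$
2\eta G+8\pi\big[(1-3\eta)A(\varepsilon')-A'\big]m^2-C(G+m^2)/\ln R .
$$
The bracket is positive for small $\eta$, by continuity of the concave function $A$. Now take $R$ large. ∎

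**Close triples.** Configurations containing a close triple can be separated from the rest at a small cost.

**Lemma 5.** *Given $R/a\ge1$ and $\eta>0$, there are $\Lambda\ge5R/a$, independent of $N$, and a symmetric Lipschitz function $\vartheta$ of the configuration with the following properties. It equals $\pi/2$ if a particle has two others within $R$. It vanishes outside $\mathcal N=\{\min r_{ij}<\Lambda a\}$. It satisfies*
$$
|\nabla\vartheta|^2\le\tfrac\eta8(\mathcal T_{\mathcal N}+\mathcal T_\sigma).
$$

*Proof.* For a triple put $s^2=r_{ij}^2+r_{jk}^2+r_{ik}^2$. Then $s$ is proportional to the distance from the subspace $x_i=x_j=x_k$, which has codimension six. Hence $s^{-4}$ is harmonic. Let $0\le\chi\le1$ be smooth, equal to 1 on $[0,\frac12]$ and to 0 on $[1,\infty)$, and put
$$
Y=\sum_{i<j<k}(a/s)^4\chi(s/\Lambda a).
$$
Then $\nabla^2Y$ is at most $Ca^{-2}\Lambda^{-6}$ times the number of triples with $s<\Lambda a$.

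Suppose $Y<1$. If a ball of radius $\Lambda a/8$ contains $n$ particles, then $\binom n3\le\Lambda^4$. By covering, each particle has at most $C\Lambda^{4/3}$ others within $\Lambda a$. By Lemma 2, the expected number of pairs within $\Lambda a$ is at most $C\Lambda^{3+\sigma}a^2\mathcal T_\sigma$. Therefore
$$
\mathbb 1_{\{Y<1\}}(\nabla^2Y)_+\le C\Lambda^{\sigma-5/3}\mathcal T_\sigma .
$$
For $p>0$ define $g$ by $g(0)=0$ and $g'(y)=(1-y)_+/(y+p)$. Since $g''\le-g'^2$, we have pointwise almost everywhere
$$
|\nabla g(Y)|^2\le-\nabla^2g(Y)+p^{-1}\mathbb 1_{\{Y<1\}}(\nabla^2Y)_+ .
$$
Multiply by $|\Psi|^2$, integrate by parts, and use the Schwarz inequality. Since $\nabla Y=0$ outside $\mathcal N$, we obtain
$$
|\nabla g(Y)|^2\le4\mathcal T_{\mathcal N}+Cp^{-1}\Lambda^{\sigma-5/3}\mathcal T_\sigma .
$$
If a particle has two others within $R$, then $Y\ge y_0=a^4/(36R^4)$. Put $\vartheta=\frac\pi2\min\{1,g(Y)/g(y_0)\}$. Since $g(y_0)\to\infty$ as $p\to0$, it suffices to choose $p$ small and then $\Lambda$ large. ∎

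**The ideal gas.** From now on $N\to\infty$ with
$$
T/T_c\to\tau\in[0,\infty),\qquad T_c=\big[\omega_x\omega_y\omega_zN/\zeta(3)\big]^{1/3},\qquad n_0=(1-\tau^3)_+ .
$$
Put $\delta=N^{-7/20}$ and $E_c=1/\delta$. Write $F_{\rm id}(\cdot)$ for the canonical free energy of $N$ ideal bosons with a given one-particle Hamiltonian, and $F_0=F_{\rm id}(h)$.

Let $J=u+tJ'$, where $J'$ is either a rank-one projection or a real function bounded by 1 and supported in a fixed ball. Take $|t|$ small, so that $h+J$ has a uniform gap above its ground state. Denote its levels by $e_j'$ and its eigenfunctions by $v_j$.

The kernel of $(h+\mathcal E)^{-1}$ is bounded by the Yukawa kernel, whose squared $L^2$ norm is $1/(8\pi\sqrt{\mathcal E})$. Hence
$$
\|\psi\|_\infty^2\le C\mathcal E^{3/2}\|\psi\|^2 \tag{11}
$$
whenever $\psi$ contains only levels of $h+J$, or of $h$, below $\mathcal E\ge1$.

**Lemma 6.** *Let $N_j$ be the occupation numbers of the ideal gas with Hamiltonian $h+J$, and let $\nu_j=(e^{(e_j'-e_0')/T}-1)^{-1}$ for $j\ge1$. The following hold uniformly in $J'$.*

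*(a) For distinct $j,k\ge1$, $\langle N_j\rangle\le\nu_j$, $\langle N_jN_k\rangle\le\nu_j\nu_k$, and $\langle N_j(N_j-1)\rangle\le2\nu_j^2$.*

*(b) $\nu_j\le CN^{1/3}$, $\sum\nu_j=\tau^3N+o(N)$, $\sum\nu_je'_j=O(N^{4/3})$, and $\rho_{\rm th}:=\sum\nu_j|v_j|^2\le CN^{1/2}$.*

*(c) $N_0/N\to n_0$ in probability.*

*(d) $F_{\rm id}(h+J)=F_0+Nn_0(e_0'-e_0)+o(N)$.*

*These statements survive the deletion of the levels above $E_c$. Adding levels above $cE_c$, with counting function $O(\mathcal E^3)$, changes the free energy by $o(1)$.*

*Proof.* With $Z_N$ the partition function,
$$
\Pr(N_j\ge m,\,N_k\ge m')=e^{-(me_j'+m'e_k')/T}Z_{N-m-m'}/Z_N .
$$
Together with $Z_N\ge e^{-e_0'/T}Z_{N-1}$, this gives (a). It also shows that $\langle N_j\rangle$ is nonincreasing in $j$.

Since $|e_j'-e_j|\le C$, the number of levels below $\mathcal E\ge1$ is $\mathcal E^3/(6\omega_x\omega_y\omega_z)+O(\mathcal E^2)$. By Eq. (11), $\sum_{e_j'\le\mathcal E}|v_j|^2\le C\mathcal E^{3/2}$. Summation by parts and the gap give (b).

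The excited occupations are independent geometric variables with means $\nu_j$, conditioned on their sum being at most $N$. Before conditioning, the sum has variance $O(N^{4/3})$. For $\tau<1$, Chebyshev's inequality gives (c). For $\tau\ge1$, lower the fugacity until the mean sum is $(1-s)N$. This can only decrease the conditioned sum stochastically. The sum therefore exceeds $(1-2s)N$ with probability tending to one, for every $s\in(0,1)$.

By the Gibbs principle, $F_{\rm id}(h+J)-F_0\ge\sum_j(e_j'-e_j)\langle N_j\rangle$. The variational principle for sums of eigenvalues gives
$$
\sum_{j\le m}(e_j'-e_j)\ge\sum_{j\le m}\langle v_j,Jv_j\rangle .
$$
After summation by parts, the terms with $j\ge1$ contribute at least
$$
\sum_{j\ge1}\langle N_j\rangle\langle v_j,Jv_j\rangle-C\nu_1 .
$$
This is $o(N)$ by (b), because $u$ vanishes at infinity. Exchanging $h$ and $h+J$ gives the opposite bound, proving (d).

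Finally, high levels multiply $Z_N$ by a factor between 1 and $\prod(1+\nu_j)$, the product running over those levels. Its logarithm decays faster than any power of $N$, since $E_c/T\ge cN^{1/60}$. The proofs of (a)–(c) apply unchanged to the truncated spectrum. ∎

**Trial states.** Let $f$ be an even, nonnegative Lipschitz function as in Eq. (3), with fixed shape in units of $a$. Put
$$
g=2|\nabla f|^2+\mu^2Kf^2,\qquad\bar g=a/(a+r)^3,
$$
so that $|g|\le C\bar g$. The Fourier transform of $K\mathbb 1_{r>a}$ is $\frac{4\pi}3(3\cos^2\theta_k-1)\cdot3j_1(ka)/(ka)$. Hence $N\hat g\to\hat w_{A_f}$ pointwise and boundedly.

**Lemma 7.** *Let $\mathcal H$ be a finite-dimensional subspace of the form domain of $h$ on which $\|\psi\|_\infty^2\le CE_c^{3/2}\|\psi\|^2$. There is a function $\Theta$ such that, for all symmetric $\Phi\in\mathcal H^{\otimes N}$, the product $\Theta\Phi$ is admissible, $\|\Theta\Phi\|^2\ge(1-C\delta)\|\Phi\|^2$, and*
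$$
\langle\Theta\Phi,H\Theta\Phi\rangle\le\Big\langle\Phi,\Big[(1+C\delta)\sum_ih_i+\sum_{i<j}(g+CN^{-1/8}\bar g)_{ij}\Big]\Phi\Big\rangle. \tag{12}
$$
*The same holds with $V=0$.*

*Proof.* Fix $R/a\ge b$ so that $f=1$ for $r\ge R$. Let $r^{(2)}$ be the second smallest pair distance, and put
$$
\Theta=\min\{1,(r^{(2)}/R-1)_+\}\prod_{i<j}f(x_i-x_j).
$$
Where $\Theta\ne0$, at most one factor $f$ differs from 1. With $\chi_{kl}=\mathbb 1_{r_{kl}<2R}$, it follows that $\Theta\le C$, $|\Theta^2-1|\le C\sum\chi_{kl}$, and $|\nabla\Theta|^2\le C\sum\bar g_{ij}$. Distinguishing zero, one, and several pairs within $2R$, we also find
$$
\Big||\nabla\Theta|^2+W\Theta^2-\sum_{i<j}g_{ij}\Big|\le C\sum_{\{i,j\}\ne\{k,l\}}\chi_{kl}\,\bar g_{ij}.
$$
The cross term in $|\nabla(\Theta\Phi)|^2$ is at most
$$
N^{-1/8}|\nabla\Theta|^2|\Phi|^2+CN^{1/8}\sum\chi_{kl}|\nabla\Phi|^2 .
$$
Each $\chi_{kl}$ thus multiplies $|\Phi|^2$, $\bar g_{ij}|\Phi|^2$, $|\nabla_i\Phi|^2$, or $V(x_i)|\Phi|^2$. In each case one of $k,l$ differs from the other indices present. Integrating over that variable with the supremum bound replaces $\chi_{kl}$ by $Ca^3E_c^{3/2}$. Summing over $k,l$ gives $CN^{-19/40}=CN^{-1/8}\delta$, which proves both estimates. ∎

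## III. RESULTS AND DISCUSSION

We first locate the binding threshold.

**Theorem 1.** *For all $b\ge1$,*
$$
\tfrac1{700}<\varepsilon_*(1)\le\varepsilon_*(b)\le\varepsilon_c,\qquad\lim_{b\to\infty}\varepsilon_*(b)=\varepsilon_c\in(0.6,1).
$$

*Proof.* The first inequality follows from Lemma 3, and the second from the definition.

If $\varepsilon>\varepsilon_c$, choose $f$ with $A_f<\varepsilon$. A normalized Gaussian $\psi$ sufficiently elongated along $z$ has $I_{A_f}[\psi^2]<0$. For large $\alpha$, we then have $\|\nabla\psi\|^2+I_{A_f}[\psi^2]<0$. Apply Lemma 7 with $V=0$ and $\Phi=\psi^{\otimes N}$. Since $\langle\sum\bar g_{ij}\rangle=O(N\ln N)$, the energy is negative for large $N$. Hence $\varepsilon_*(b)\le\varepsilon_c$.

If $\varepsilon<\varepsilon_c$, apply Lemmas 4 and 3 with $R=ba$ and $L=\infty$. They give $\mathcal T+W\ge(2\eta-Cb^{-\sigma/4})\mathcal T\ge0$ for large $b$. ∎

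Let $F$ be the canonical free energy of $H$. Let $\gamma_N$ be the one-particle density matrix of its Gibbs state, with trace $N$ and density $n(x)$. At $T=0$ these refer to a ground state.

**Theorem 2.** *Fix the trap, $\alpha>0$, $b\ge1$, and $0\le\varepsilon<\varepsilon_*(b)$. As $N\to\infty$ with $T/T_c\to\tau$,*
$$
\frac{F-F_0}N\to E(\varepsilon),\qquad\Big\|\frac{\gamma_N}N-|\phi\rangle\langle\phi|\Big\|\to0 \tag{13}
$$
*in operator norm, and $n/N\to\phi^2$ in $L^1$ on every bounded set. In particular, the condensate fraction tends to $(1-\tau^3)_+$. If instead $\varepsilon>\varepsilon_*(b)$, then $(F-F_0)/N\to-\infty$.*

*Proof. Step 1: replacing the interaction.* By Theorem 1 and Lemma 1 we can fix $\varepsilon<A'<A$. Set $\sigma=1/15$ and $L=N^{-1/10}$. Fix $\eta$ small enough for Eq. (2) and Lemma 4. Fix $R/a$ large enough for Lemma 4, and so that the coefficient in Eq. (8) is at most $\eta/4$. Take $\vartheta$, $\Lambda$, and $\mathcal N$ from Lemma 5. By Lemma 2,
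$$
\mathbb 1_{\mathcal N}\le Ca^2\mathcal T_\sigma . \tag{14}
$$
Apply Lemmas 4 and 3 to $\Psi\cos\vartheta$. Apply Eq. (2) to $\Psi\sin\vartheta$, which vanishes outside $\mathcal N$. Add the results, using
$$
|\nabla_i(\Psi\cos\vartheta)|^2+|\nabla_i(\Psi\sin\vartheta)|^2=|\nabla_i\Psi|^2+|\nabla_i\vartheta|^2|\Psi|^2 .
$$
This gives
$$
(1-2\eta)\mathcal T_{\mathcal N}+\tfrac\eta4\mathcal T_\sigma+|\nabla\vartheta|^2+W\ge\cos^2\vartheta\sum_{i<j}(U_L)_{ij}.
$$
By Eq. (14), removing $\cos^2\vartheta$ costs at most $CN^2a^3L^{-3}\mathcal T_\sigma=o(1)\mathcal T_\sigma$. Thus, for large $N$,
$$
W\ge\sum_{i<j}(U_L)_{ij}-\sum_i\int\chi_i|\nabla_i\Psi|^2, \tag{15}
$$
$$
\chi_i=(1-\tfrac32\eta)\mathbb 1_{\mathcal N}+\tfrac\eta2\min\{1,a/t_i\}^{1-\sigma}\le1-\eta .
$$

*Step 2: retaining the low momenta.* Let $P$ project onto $h\le E_c$, and let $Q=1-P$. Regard $\Psi$ as a function $\psi$ of $x_i$, with the other coordinates fixed. Then
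$$
\int\chi_i|\nabla\psi|^2\le(1-\eta^2)\langle\psi,hQ\psi\rangle+(1+\eta^{-1})\int\chi_i|\nabla P\psi|^2 .
$$
Suppose first that the other particles contain no pair closer than $\Lambda a$. Outside the balls of radius $\ell=N^{-5/8}$ around them, $\chi_i\le(a/\ell)^{1-\sigma}$. A derivative raises the oscillator energy by at most one quantum, so Eq. (11) applies to $\nabla P\psi$. The last integral is therefore at most
$$
\big[CN\ell^3E_c^{3/2}+(a/\ell)^{1-\sigma}\big]\|\nabla P\psi\|^2\le C\delta\langle\psi,hP\psi\rangle .
$$
If the other particles do contain such a pair, bound the integral by $E_c\|\psi\|^2$. By Eq. (14), these contributions total at most $CNE_ca^2\mathcal T\le CN^{-13/20}\sum h_i$. We conclude that
$$
H\ge\sum_i\tilde h_i+\sum_{i<j}(U_L)_{ij},\qquad\tilde h=(1-C\delta)hP+\tfrac12\eta^2hQ . \tag{16}
$$

*Step 3: lower bound.* Since $\hat U_L\ge0$, the $U_L$ energy of the measure $\sum_i\delta_{x_i}-N\phi^2$ is nonnegative [16]. Expand this energy. Property 3, $\widehat{\phi^2}\in L^1$, and $U_L(0)=o(1)$ give
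$$
\sum_{i<j}(U_L)_{ij}\ge\sum_iu(x_i)-N\big[I+C(A-A')+o(1)\big].
$$
For $J=u+tJ'$ we have $PJQ+QJP\ge-E_c^{-1/2}P-CE_c^{1/2}Q$. Hence
$$
\tilde h+J\ge(1-C\delta)P(h+J)P+\tfrac14\eta^2hQ-o(1).
$$
The eigenvalues of $P(h+J)P$ on the range of $P$ are at least the corresponding $e_j'$. The $Q$ block is negligible by Lemma 6. By the Gibbs principle and Lemma 6(b), the factor $1-C\delta$ changes the free energy by $O(\delta N^{4/3})=o(N)$.

Let $F_t$ be the free energy of $H+t\sum_iJ_i'$. By the min-max principle, dropping the core conditions on the right side of Eq. (16) only lowers its eigenvalues. Use Lemma 6(d), Eq. (5), and perturbation theory for the isolated level $e_0'$. Letting $A'\to A$ after $N\to\infty$, we obtain
$$
F_t\ge F_0+N\big[E+t\langle\phi,J'\phi\rangle-Ct^2-o(1)\big], \tag{17}
$$
uniformly in $J'$.

*Step 4: upper bound.* Let $\mathcal H$ be spanned by the eigenfunctions of $h+u$ below $E_c$. Let $\Gamma$ be the ideal Gibbs state of $h+u$ built on $\mathcal H$.

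This state is diagonal in the occupation numbers. By Lemma 6(a), its two-particle density differs from $\langle N_0(N_0-1)\rangle v_0(x)^2v_0(y)^2$ by at most
$$
C\big[\bar\rho(x)\rho_{\rm th}(y)+\rho_{\rm th}(x)\bar\rho(y)\big],\qquad\bar\rho=Nv_0^2+\rho_{\rm th}.
$$
Lemma 6(b) gives $\int\bar\rho\le CN$ and $\bar g*\rho_{\rm th}\le CaN^{1/2}\ln N$. With Lemma 6(c), it follows that in $\Gamma$
$$
\Big\langle\sum\bar g_{ij}\Big\rangle=O(N\ln N),\quad
\Big\langle\sum g_{ij}\Big\rangle=NI_{A_f}[\phi^2]+o(N),\quad
\Big\langle\sum u(x_i)\Big\rangle=2NI+o(N).
$$
Since $H\ge0$, Lemma 7 and the min-max principle bound the eigenvalues of $H$ by $(1-C\delta)^{-1}$ times those of the bracket in Eq. (12), compressed to the symmetric part of $\mathcal H^{\otimes N}$. The Gibbs principle with trial state $\Gamma$ gives
$$
F\le F_{\rm id}(h+u)-2NI+NI_{A_f}[\phi^2]+o(N).
$$
Let $A_f\to A$ after $N\to\infty$. Lemma 6(d) and Eq. (5) yield $F\le F_0+NE+o(N)$. Together with Eq. (17) at $t=0$, this proves the limit of the free energy.

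*Step 5: the condensate.* The Gibbs principle gives $F_t\le F+t\operatorname{tr}J'\gamma_N$. By Eq. (17) and Step 4, for both signs of $t$,
$$
t\operatorname{tr}J'\big(\gamma_N/N-|\phi\rangle\langle\phi|\big)\ge-Ct^2-o(1).
$$
Let $N\to\infty$ and then $t\to0$. The trace tends to zero uniformly in $J'$. Rank-one projections give convergence in operator norm, and bounded functions give local $L^1$ convergence.

*Step 6: collapse.* If $\varepsilon>\varepsilon_*(b)$, some fixed number $m$ of particles has an admissible state with $\mathcal T+W\le-c/a^2$, supported in a ball of radius $Ca$. Place $\lfloor N/m\rfloor$ copies on a lattice of spacing $N^{-1/3}$ in a bounded region. Put the remaining particles on separate sites in packets of width $a$, and symmetrize. The supports are disjoint, and all other energies total $O(N^2)$. Hence $F\le-cN^3$, whereas $F_0\ge-CN^{4/3}$. ∎

The limit in Eq. (13) does not depend on $b$. In particular, it holds for every $\varepsilon\le0.6$ once $b$ is a sufficiently large constant. This includes the value $\varepsilon=0.31$ of Ref. [6], at which Lemma 1 gives $0.94<A<1$.

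We now consider cylindrical traps, $\omega_x=\omega_y=\lambda\omega_z$, with $\tau<1$ and $0<\varepsilon<\varepsilon_*(b)$. By Theorem 2, switching on the dipoles changes the limiting free energy per particle by $\Delta=E(\varepsilon)-E(0)$. Define
$$
X[\rho]=\frac{\int\cos^2\theta_k\,|\hat\rho|^2}{\int|\hat\rho|^2},\qquad
\mathcal D[\rho]=4\pi\alpha\|\rho\|_2^2\,\big[A-1+\varepsilon(3X[\rho]-1)\big].
$$
Let $\rho_\varepsilon$ and $\rho_0$ be the GP densities with and without dipoles. Using each as a trial density for the other functional gives
$$
\mathcal D[\rho_\varepsilon]\le\Delta\le\mathcal D[\rho_0]. \tag{18}
$$

**Lemma 8.** *For either density, $X\to0$ as $\lambda\to\infty$ and $X\to1$ as $\lambda\to0$, uniformly in $\alpha>0$ and $n_0>0$.*

*Proof.* Absorb $n_0$ into $\alpha$, so that $\rho=\phi^2$ has unit mass. We have $c\alpha\le\hat w_A\le C\alpha$. Put $s_\nu^2=(\omega_\nu+E)/\omega_\nu^2$, and let $\tilde\rho$ be the normalized density in the coordinates $x_\nu/s_\nu$.

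The oscillator energy in direction $\nu$ is at most $\omega_\nu/2+E$. Hence $\tilde\rho$ has bounded second moments, and $\|\partial_\nu\sqrt{\tilde\rho}\|_2\le2$ if $\omega_\nu>E$.

A Gaussian trial density with variances $(\omega_\nu+E/2)/\omega_\nu^2$ gives $E\le3E/8+C\alpha/(s_xs_ys_z)$. Thus $Es_xs_ys_z\le C\alpha$. Since $I\le E$, this implies $\|\tilde\rho\|_2\le C$.

For any normalized real $\psi$, the excess of the GP functional over its minimum is at least $I_A[\psi^2-\rho]$, because $\phi$ is the ground state of $h+u$. Translating the even function $\phi$ by $y$ in direction $\nu$ costs $\omega_\nu^2y^2/4$. Therefore $\alpha\|\partial_\nu\rho\|_2^2\le C\omega_\nu^2$, and so $\|\partial_\nu\tilde\rho\|_2\le C$ if $\omega_\nu\le E$.

In both cases $\partial_\nu\tilde\rho^{3/2}$ is bounded in $L^1$. Sobolev's inequality bounds $\tilde\rho$ in $L^{9/4}$. By Rellich's theorem and the moment bound, these densities form a precompact set in $L^1\cap L^2$, and all its limit points have unit mass. Finally, $s_z/s_x$ lies between $\sqrt\lambda$ and $\lambda$. Dominated convergence along convergent subsequences proves the claim. ∎

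Explicit values are available at weak coupling. As $\alpha\to0$, $\phi/\sqrt{n_0}$ tends in $H^1$ to the oscillator ground state $\varphi_0$. Hence $E=I+o(\alpha)$, and
$$
\Delta=4\pi\alpha n_0^2\|\varphi_0\|_4^4\,\big[A-1+\varepsilon(3X_\lambda-1)\big]+o(\alpha),\qquad
X_\lambda=\int_0^1\frac{t^2\,dt}{t^2+\lambda(1-t^2)} . \tag{19}
$$
Stationarity under dilations gives $\int V\phi^2=(E+n_0e_0)/2+I/4$. This trap energy measures the size of the condensate, and the dipoles change it by $\frac34\Delta+o(\alpha)$.

### A. Cigar-shaped traps

Since $A<1$, Eq. (18) gives $\Delta<0$ whenever $X[\rho_0]\le1/3$. By Lemma 8 there is $\lambda_0(\varepsilon)$ such that
$$
\Delta<0\quad\text{for all }\lambda>\lambda_0,\ \alpha>0,\ \tau<1 .
$$
The same sign holds in a spherical trap, where $X[\rho_0]=1/3$ by symmetry.

For $\lambda=10$ and $\varepsilon=0.31$, the values used in Ref. [6], we have $X_\lambda\approx0.102$. The bracket in Eq. (19) lies between $-0.28$ and $-0.21$. At weak coupling the free energy therefore decreases and the condensate contracts.

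### B. Disk-shaped traps

As $X\to1$, the bracket in $\mathcal D$ tends to $A-1+2\varepsilon$. This is positive: concavity gives $A\ge1-0.65\,\varepsilon$ for $\varepsilon\le0.6$, and $A>\varepsilon$ covers the remaining range. After increasing $\lambda_0$ if necessary, Eq. (18) and Lemma 8 give
$$
\Delta>0\quad\text{for all }\lambda<1/\lambda_0,\ \alpha>0,\ \tau<1 .
$$
For $\lambda=0.1$ and $\varepsilon=0.31$, we have $X_\lambda\approx0.65$. The bracket in Eq. (19) lies between $0.23$ and $0.30$, so at weak coupling the condensate expands.

Since $X_\lambda$ decreases strictly from 1 to 0, the bracket vanishes at exactly one aspect ratio, determined by
$$
X_\lambda=\frac13+\frac{1-A(\varepsilon)}{3\varepsilon}.
$$
This trap is strictly oblate, because the dipoles also reduce the scattering length. The Born approximation $A=1$ would place the change of sign at $\lambda=1$.

## IV. CONCLUSION

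We have derived dipolar GP theory from the many-body Hamiltonian in the GP limit, for all bounded $T/T_c$. It gives the interaction free energy and the condensate for every dipole strength below the threshold for self-bound clusters, and the gas collapses above that threshold. The geometric effect observed in Ref. [6] follows at every coupling and every $T<T_c$ in sufficiently anisotropic traps.

The value of the threshold without a three-body core remains undetermined. We have shown only that $1/700<\varepsilon_*(1)\le\varepsilon_c<1$, so our statements at $\varepsilon=0.31$ are proved for large fixed $b$. They extend to $b=1$ if $\varepsilon_*(1)>0.31$. We have not obtained a convergence rate, an explicit $\lambda_0$, or the superfluid fraction.

## References

[1] F. Dalfovo, S. Giorgini, L. P. Pitaevskii, and S. Stringari, Rev. Mod. Phys. **71**, 463 (1999).

[2] A. Griesmaier *et al.*, Phys. Rev. Lett. **94**, 160401 (2005); T. Lahaye *et al.*, Rep. Prog. Phys. **72**, 126401 (2009).

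[3] S. Yi and L. You, Phys. Rev. A **61**, 041604(R) (2000); **63**, 053607 (2001).

[4] L. Santos, G. V. Shlyapnikov, P. Zoller, and M. Lewenstein, Phys. Rev. Lett. **85**, 1791 (2000).

[5] D. H. J. O'Dell, S. Giovanazzi, and C. Eberlein, Phys. Rev. Lett. **92**, 250401 (2004).

[6] K. Nho and D. P. Landau, arXiv:cond-mat/0509498 (2005).

[7] D. C. E. Bortolotti, S. Ronen, J. L. Bohn, and D. Blume, arXiv:cond-mat/0604432 (2006); S. Ronen *et al.*, arXiv:cond-mat/0605315 (2006).

[8] E. H. Lieb, R. Seiringer, and J. Yngvason, Phys. Rev. A **61**, 043602 (2000); E. H. Lieb and R. Seiringer, Phys. Rev. Lett. **88**, 170409 (2002).

[9] A. Deuchert, R. Seiringer, and J. Yngvason, Commun. Math. Phys. **368**, 723 (2019), arXiv:1803.05180.

[10] J. O. Lee, arXiv:0803.0533 (2008); J. Yin, arXiv:0808.4066 (2008).

[11] A. Triay, SIAM J. Math. Anal. **50**, 33 (2018), arXiv:1703.03746.

[12] L. Reichmann and A. Triay, arXiv:2607.00859 (2026).

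[13] F. J. Dyson, Phys. Rev. **106**, 20 (1957); E. H. Lieb and J. Yngvason, Phys. Rev. Lett. **80**, 2504 (1998).

[14] E. H. Lieb, R. Seiringer, and J. P. Solovej, Phys. Rev. A **71**, 053605 (2005).

[15] C. Fefferman and R. de la Llave, Rev. Mat. Iberoam. **2**, 119 (1986).

[16] L. Onsager, J. Phys. Chem. **43**, 189 (1939).

[17] J. O. Lee and J. Yin, arXiv:0908.0109 (2009).
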